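\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\dist}{\operatorname{dist}}

\title{Posterior sampling at Gaussian cost\\ for general log-concave spatial models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Gaussian spatial models scale to large data because a posterior draw is a problem in structured linear algebra. When the outcomes or the latent process are not Gaussian, one usually settles for a biased approximation or for a Markov chain of unknown mixing time. We prove that log-concavity is enough to recover the Gaussian cost. First, a log-concave Markov random field on a planar graph or a two-dimensional mesh can be sampled in $\Ot(n^{3/2})$ operations, the cost of one classical sparse Cholesky factorization. Second, almost linear time suffices on graphs of subpolynomial treewidth. Third, the posterior of a coregionalized Mat\'ern process of any smoothness, observed at $n$ scattered locations in any fixed dimension through a log-concave likelihood, can be sampled in $n^{1+\delta}$ operations for every $\delta>0$. The bounds include all preprocessing, hold for every data set, and guarantee inverse polynomial error in total variation. Factors may be nonsmooth or impose hard constraints; we only ask that they have short piecewise polynomial descriptions and polynomially bounded scales. Covariance hyperparameters are held fixed. The algorithms use Parisi--Sourlas dimensional reduction to express a draw through a random convex program, which inherits the spatial structure of the model.
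\end{abstract}

\section{Introduction}

Large geolocated data sets are commonly analysed through a latent spatial process. If this process and the outcomes are Gaussian, the cost of a posterior draw is well understood. A Markov random field on a planar mesh with $n$ nodes is sampled in $O(n^{3/2})$ operations by nested dissection (George, 1973; Lipton et al., 1979; Rue, 2001). Sparse directed acyclic graphs (DAGs) give inexpensive approximations to Mat\'ern processes (Vecchia, 1988; Datta et al., 2016), which are provably accurate at near linear cost for Green's functions of elliptic operators (Sch\"afer et al., 2021).

Counts, binary outcomes, censoring, shape constraints and edge-preserving priors all break this analysis. Peruzzi and Dunson (2024) pose the problem of building multivariate spatial models that have non-Gaussian components and remain computable on massive data. They place the latent process on a sparse mesh and update one block at a time with a preconditioned Langevin step. Each sweep has linear cost and their adaptive scheme converges, but the number of sweeps is not bounded. Laplace approximations (Rue et al., 2009; Zilber and Katzfuss, 2021) avoid the question of mixing at the price of an error that further computation does not remove.

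General theory leaves a large gap. Mixing bounds for the Gibbs sampler grow with the condition number (Ascolani et al., 2024), which under infill sampling is a power of $n$ that increases with the smoothness of the field. Subpolynomially many gradient queries suffice for well-conditioned targets if computation between queries is free (OpenAI, 2026). Polynomial time guarantees for Gaussian process priors have been obtained for smooth likelihoods and typical data (Altmeyer, 2022; Nickl and Wang, 2024). Without conditioning assumptions, the best general bounds known to us are $\Ot(n^3)$ density evaluations to round a log-concave law (Liu et al., 2026) and $\Ot(m)$ iterations to sample a polytope with $m$ facets (Gu et al., 2026). Each of those iterations reads every constraint, so the total is at least quadratic however sparse the model is.

We close this gap for log-concave models. On meshes and planar graphs we sample within the classical nested dissection cost, with no Gaussian assumption on either the likelihood or the latent process. For Mat\'ern priors we sample in almost linear time, and the target is the posterior under the full process, with no DAG approximation. No warm start, rounding or assumption on how the data arose is needed.

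Our starting point is the observation of Parisi and Sourlas (1979) that a Gibbs measure is the one-point law of a random elliptic equation in two additional dimensions. Klein et al.\ (1984) and Albeverio et al.\ (2020) made this rigorous. It may be viewed as an exact counterpart of sampling by perturbed optimization (Papandreou and Yuille, 2011; Bardsley et al., 2014). We claim no novelty for this principle, and we prove the finite version that we need. In that version every variable is replaced by polylogarithmically many, and the graph and the covariance kernel are unchanged. To solve the resulting program we adapt the robust interior point method of Cohen et al.\ (2021), Lee et al.\ (2019) and Dong et al.\ (2021). The closest optimization results are those of Dong et al.\ (2021, 2024) on linear programs with small treewidth or small separators, and of Dong et al.\ (2022) on the oracle complexity of sums of convex functions. Our contribution is the three sampling theorems of Section~\ref{s:model}.

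Section~\ref{s:method} presents the sampler and its two main ingredients. Sections~\ref{s:graph} and~\ref{s:matern} prove the theorems for graphical models and for Mat\'ern processes. The supplementary material contains the proofs of the two ingredients.

\section{Log-concave spatial models for non-Gaussian data}\label{s:model}

\subsection{Factors and cost model}

We count operations on real numbers, including elementary functions and standard normal draws. A single large parameter $N\ge n$ bounds all scales in the problem and the inverse accuracy. To \emph{sample} a law means to output a vector whose law is within $1/N$ of it in total variation. The notation $\Ot$ hides powers of $\log N$. A quantity is \emph{polynomial} if it is $N^{O(1)}$, and \emph{negligible} if it can be made smaller than any prescribed power of $1/N$ by adjusting constants. We freely replace $N$ by a fixed power of itself. The typical case is $N=n^{O(1)}$.

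A \emph{factor} is a closed convex function $f:\R^r\to(-\infty,\infty]$, with $r=O(1)$, such that:
\begin{itemize}
\item[(F1)] $|f|\le N$ on the ball of radius $1/N$ about the origin, and $f=\infty$ outside the ball of radius $N$;
\item[(F2)] its epigraph is given by a Boolean formula of size $\Ot(1)$ in polynomial inequalities of degree $\Ot(1)$.
\end{itemize}
Condition (F1) says that we know one interior point of the support, which may lie far in the tails. Truncation to a polynomial radius is harmless whenever the target has polynomial second moments.

Condition (F2) holds as it stands for Gaussian, Laplace, Huber, quantile, hinge and total variation terms, and for linear or convex quadratic constraints. It also covers the Poisson, binomial, negative binomial and probit likelihoods, because changing each factor by a uniformly negligible amount changes the target negligibly. Indeed, take $e^t$, $\log(1+e^t)$ or $-\log\Phi(t)$ on the range where the function and its argument are polynomial. This range splits into $O(\log N)$ intervals, on each of which the second derivative is either negligible or has a geometrically convergent Taylor series. Truncate the series, add the error bound to keep it nonnegative, and integrate twice.

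\subsection{Main results}

We first consider targets
\begin{equation}\label{e:mrf}
\pi(x)\propto\exp\Big\{-\sum_\alpha f_\alpha(x_\alpha)\Big\}
\end{equation}
with at most $n$ variables and $n$ factors. Here $x_\alpha$ is the subvector on which $f_\alpha$ depends, called its scope, and every variable lies in some scope. The \emph{interaction graph} joins variables that share a scope. A \emph{tree decomposition} is a rooted binary tree with $O(n)$ nodes $v$, each carrying a bag $B_v$ of variables, such that every scope lies in a bag and the bags containing any given variable form a subtree. We call \eqref{e:mrf} a \emph{$d$-dimensional mesh model} if the variables are attached, $O(1)$ at a time, to the cells of a cubic grid with $O(n)$ cells, and each scope has bounded diameter. For fixed hyperparameters, bounded block size and log-concave outcomes, the cubic meshed Gaussian processes used by Peruzzi and Dunson (2024) give mesh models.

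\begin{theorem}\label{t:mesh}
Given a tree decomposition with $S=\sum_v|B_v|^2$, the law \eqref{e:mrf} can be sampled in $\Ot(\sqrt n\,(n+S))$ operations. In particular, the cost is $\Ot(n^{3/2})$ for planar interaction graphs and two-dimensional mesh models, and $\Ot(n^{5/2-2/d})$ for mesh models of fixed dimension $d\ge3$.
\end{theorem}

For comparison, classical nested dissection of a Gaussian model costs order $n^{3-3/d}$. For space--time meshes this is $n^2$, while our bound is $\Ot(n^{11/6})$. Time series, narrow domains and treed DAGs have small bags, and there we can do better.

\begin{theorem}\label{t:tree}
Fix $\delta>0$. Given a tree decomposition with bags of size at most $\tau$, the law \eqref{e:mrf} can be sampled in $n^{1+\delta}(\tau\log N)^{O_\delta(1)}$ operations.
\end{theorem}

Next, let $v_1,\dots,v_q$ be independent centered Mat\'ern processes on $\R^d$, with smoothness parameters $\nu_1,\dots,\nu_q>0$ and with variances and inverse ranges in $[1/N,N]$. Let $\ell_1,\dots,\ell_n$ be any locations with pairwise distances in $[1/N,N]$. Put $x_i=\mu_i+(v_1(\ell_i),\dots,v_q(\ell_i))$, where $|\mu_i|\le N$, and let $C$ be the covariance of $x$. With regression coefficients $\beta\in\R^p$, the posterior is
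\begin{equation}\label{e:gp}
\pi(x,\beta)\propto\cN(x;\mu,C)\exp\Big\{-\sum_{i=1}^n f_i(x_i,\beta)\Big\}.
\end{equation}
The factors $f_i$ are otherwise arbitrary. They absorb the loadings of a linear model of coregionalization, the covariates, outcomes of different types, missing outcomes and a log-concave prior on $\beta$. Prediction locations are locations without data.

\begin{theorem}\label{t:matern}
Fix $d,p,q,\nu_1,\dots,\nu_q$ and $\delta>0$. The law \eqref{e:gp} can be sampled in $O(nN^\delta)$ operations. Hence, if $N=n^{O(1)}$, the cost is $O(n^{1+\delta})$ for every fixed $\delta>0$.
\end{theorem}

\section{Sampling by perturbed optimization}\label{s:method}

\subsection{Lifting the model to a torus}

For each factor we add a variable $t_\alpha$, and replace $e^{-f_\alpha(x_\alpha)}$ by $e^{-t_\alpha}$ restricted to
\[
K_\alpha=\{(x_\alpha,t_\alpha): f_\alpha(x_\alpha)-2N\le t_\alpha\le t_{\max}\}.
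\]
If $t_{\max}=\infty$, the original variables keep their law. By (F1) and convexity $f_\alpha\ge-N^{O(1)}$, and the total mass is at least $\exp(-N^{O(1)})$. So a polynomial $t_{\max}$ removes a negligible fraction of it. The support is now polynomially bounded. Hence we may also give independent centered Gaussian priors, of large polynomial variance, to all variables that have no Gaussian prior. After renaming the variables and enlarging $N$, both \eqref{e:mrf} and \eqref{e:gp} take the form
\begin{equation}\label{e:normal}
\pi(x)\propto\cN(x;\mu,C)\,e^{-c\cdot x}\,\mathbf 1_K(x),\qquad K=\{x: x_\alpha\in K_\alpha\text{ for all }\alpha\}.
\end{equation}
Here $K$ and each $K_\alpha$ lie between the centered balls of radii $1/N$ and $N$, while $|c|,|\mu|\le N$ and $N^{-1}I\preceq C\preceq NI$. For \eqref{e:mrf}, $C$ is diagonal. For \eqref{e:gp}, the lower bound on $C$ is checked in Section~\ref{s:kernel}.

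Fix an integer $k\ge3$, and let $L=k^2$ and $\T=(\R/L\Z)^2$. Let $e_1=1/L,e_2,\dots,e_D$ be the real orthonormal Fourier modes on $\T$ with frequencies $|p_j|\le1$, so that $D=O(k^4)$. Set
\[
a_j=(1+|p_j|^2)^k,\qquad \gamma_j=4\pi k(1+|p_j|^2)^{k-1}.
\]

\medskip\hrule\smallskip
\noindent\textbf{Algorithm 1} Posterior sampling of model \eqref{e:normal}.
\smallskip\hrule
\begin{enumerate}
\item Draw $\zeta_0,\dots,\zeta_D$ independently from $\cN(0,C)$. Put $\eta_j=L\mu\mathbf 1_{j=1}+\sqrt{\gamma_j}\,\zeta_j/a_j$.
\item Writing $\phi_u(z)=\sum_ju_je_j(z)$, solve
\begin{equation}\label{e:lift}
\min_{u_1,\dots,u_D}\ \frac12\sum_ja_j(u_j-\eta_j)^\top C^{-1}(u_j-\eta_j)+Lc\cdot u_1
\quad\text{subject to }\phi_u(\T)\subset K.
\end{equation}
\item Return $\phi_u(0)+\sigma\zeta_0$.
\end{enumerate}
\hrule\medskip

\begin{proposition}\label{p:lift}
There are $k=O(\log N)$ and $\sigma=N^{-O(1)}$ for which Algorithm 1 samples \eqref{e:normal}. This remains true if, except with negligible probability, the minimizer of \eqref{e:lift} is computed with negligible error.
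\end{proposition}

See Section~\ref{a:lift} for the proof. Note that $D=\Ot(1)$, and that $1\le a_j\le2^k$ is polynomial. We work on the event that $\eta$ is polynomial, whose complement has negligible probability.

The constraint in \eqref{e:lift} splits over the factors. Let $u_\alpha$ collect the $\Ot(1)$ coefficients of the variables in scope $\alpha$. The condition $\phi_{u_\alpha}(\T)\subset K_\alpha$ defines a convex body lying between centered balls of inverse polynomial and polynomial radii. In terms of the sines and cosines of the two angles of $z$, (F2) makes it a universal sentence in four real variables, with $\Ot(1)$ polynomials of degree $\Ot(1)$. A sentence in a fixed number of variables can be decided with a number of operations polynomial in its size and degree (Renegar, 1992). Hence bisection evaluates the gauge $g_\alpha$ of the body to negligible error in time $\Ot(1)$.

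We restrict $u$ to a polynomial cube containing the feasible set, and replace the constraints by the penalty
\begin{equation}\label{e:pen}
M\sum_\alpha\big(g_\alpha(u_\alpha)-1\big)_+ .
\end{equation}
For a large polynomial $M$ the minimizer is unchanged, because dividing an infeasible $u$ by $\max_\alpha g_\alpha(u_\alpha)$ makes it feasible and lowers the penalized objective. This objective is strongly convex with inverse polynomial modulus, so it suffices to minimize it up to a negligible additive error.

\subsection{Minimizing sums of low-dimensional convex functions}

\begin{proposition}\label{p:ipm}
Let $F(x)=\sum_{\alpha=1}^mF_\alpha(x_\alpha)$ on the cube $\|x\|_\infty\le N$. Suppose each $F_\alpha$ is convex, $N$-Lipschitz and bounded by $N$ in absolute value, depends on fewer than $d_0\le N$ coordinates, and can be evaluated to negligible error. Let $w_\alpha\ge1$ be weights with sum $W\le N$. Except with negligible probability, $F$ can be minimized to within $1/N$ by an algorithm with the following properties, where $\Ot$ also hides powers of $d_0$.
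\begin{itemize}
\item[(i)] It makes $\Ot(\sqrt W)$ iterations. Each uses $\Ot(m)$ operations and one linear solve with a matrix $\sum_\alpha H_\alpha$, where $H_\alpha$ is supported and positive definite on scope $\alpha$.
\item[(ii)] The function $F_\alpha$ is evaluated, and $H_\alpha$ is changed, only when term $\alpha$ is \emph{refreshed}. A refresh uses $\Ot(1)$ evaluations and operations.
\item[(iii)] All terms are refreshed at the start. After an iteration whose index is an odd multiple of $2^l$, the refreshed terms have total weight $\Ot(4^l)$. The weights of all refreshes sum to $\Ot(W)$.
\end{itemize}
\end{proposition}

Section~\ref{a:ipm} gives the proof. Theorem~\ref{t:mesh} uses the slow change of the matrix. Theorems~\ref{t:tree} and~\ref{t:matern} use the bound on evaluations, each of which will be a recursive call. We also use the fact that a Lipschitz convex function on a cube can be minimized from approximate evaluations at a cost polynomial in the dimension and in $\log N$, by the ellipsoid method (Gr\"otschel et al., 1988).

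\section{Meshed and other sparse graphical models}\label{s:graph}

In this section $C$ is diagonal. Assign the linear and quadratic terms of each variable in \eqref{e:lift} to one factor containing it. The penalized objective is then a sum as in Proposition~\ref{p:ipm}. Its scopes are those of \eqref{e:mrf}, with every variable replaced by $D$ copies and with $D$ private variables added to each scope.

\begin{proof}[Proof of Theorem~\ref{t:mesh}]
Apply Proposition~\ref{p:ipm} with unit weights, eliminating private variables within their own terms. Only the linear systems remain to be handled.

Assign each term to a bag containing its scope. The \emph{front} of node $v$ is the sum of the matrices $H_\alpha$ assigned to $v$ and of the Schur complements of its children. It has order $b_v=D|B_v|$. The Schur complement of $v$ is obtained from the front by eliminating the variables absent from the parent bag. The eliminated block is positive definite because $\sum_\alpha H_\alpha$ is. We store each front, the inverse of this block, and the Schur complement. A solve then takes one upward and one downward sweep, at cost $\Ot(n+S)$.

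Fix $\omega\le5/2$ such that $b\times b$ matrices can be multiplied and inverted in $O(b^\omega)$ operations (Coppersmith and Winograd, 1990). The initial factorization costs $\Ot(n+\sum_vb_v^\omega)=\Ot(n+\sqrt nS)$. Suppose a front changes by a matrix of rank $r\le b_v$, given in factored form. By the Woodbury identity, the stored inverse and Schur complement change by matrices of rank at most $r$. These changes are found, both in factored form and explicitly, in $O(b_v^2r^{\omega-2})$ operations, by splitting all products into $r\times r$ blocks. If the incoming ranks sum to more than $b_v$, we use the explicit changes and take $r=b_v$.

When $j$ terms are refreshed, every rank is $\Ot(j)$, so the update costs $\Ot(n+Sj^{\omega-2})$. By (iii), all updates together cost
\[
\sum_{l\le O(\log N)}\Ot\big(2^{-l}\sqrt n\,(n+S\,4^{l(\omega-2)})\big)=\Ot\big(\sqrt n\,(n+S)\big).
\]

It remains to bound $S$. For mesh models, recursively bisect the longest side of the grid. At depth $j$ there are $2^j$ bags of size $O((n/2^j)^{1-1/d})$. Thus $S=O(n\log n)$ if $d=2$, and $S=O(n^{2-2/d})$ if $d\ge3$. For planar graphs, use the separator recursion of Lipton et al.\ (1979), alternately balancing all vertices of a piece and its boundary vertices. The bag of a piece is its boundary, of size $b$, together with its separator, of size $s=O(\sqrt{\text{size of the piece}})$. Summed over all pieces, $\sum s^2=O(n\log n)$. The boundaries of the two children satisfy $b_1^2+b_2^2\le1.1b^2+O(s^2)$ at every step, and $b_1^2+b_2^2\le0.6b^2+O(s^2)$ when the boundary is split no worse than $2:1$. Hence $\sum b^2=O(\sum s^2)$ and $S=O(n\log n)$.
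\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tree}]
By duplicating bags, assume that each node carries at most one term. A binary tree with $m\ge R$ nodes can be cut, in linear time, into $O(R)$ subtrees, each with at most $m/R$ nodes and at most three edges to the rest (Frederickson, 1997).

For a subtree $c$, let $F_c$ be the minimum of the sum of its terms over the variables that occur in no other subtree. This is a convex function, with polynomial Lipschitz constant, of $\Ot(\tau)$ shared variables. Evaluating it is a problem of the same kind on the subtree, with those variables fixed. Apply Proposition~\ref{p:ipm} to $\sum_cF_c$ with unit weights and dense linear algebra, and recover the remaining variables by one more call per subtree. For an absolute constant $A$, the cost satisfies
\[
T(m)\le(\tau\log N)^A\big(R\,T(m/R)+R^A+m\big).
\]
Trees with fewer than $R$ nodes are handled by the ellipsoid method. Take $R=\lceil n^{\delta/A}\rceil$. The recursion has depth $O(1/\delta)$, so the accuracies it requires remain inverse polynomial, and the bound follows.
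\end{proof}

\section{Coregionalized Mat\'ern processes}\label{s:matern}

Here we prove Theorem~\ref{t:matern}. The precision matrix is dense and there are no small separators. We use instead the fact that a small cube interacts with the long-range part of the kernel through only $\Ot(1)$ numbers.

\subsection{A multiscale factorization}\label{s:kernel}

Up to a factor that is polynomially bounded above and below, a Mat\'ern kernel with smoothness $\nu$ and inverse range $\kappa$ is
\[
C(\ell,\ell')=\int_0^\infty t^{\nu-1}e^{-\kappa^2t}e^{-|\ell-\ell'|^2/4t}\,dt .
\]
The range $t\le N^{-3}$ contributes a matrix with inverse polynomial diagonal and superpolynomially small off-diagonal entries. The rest is positive semidefinite. So the smallest eigenvalue of $C$ is at least inverse polynomial.

As in Beylkin and Monz\'on (2010), apply the trapezoidal rule in $\log t$, with step $(\log N)^{-2}$. The integrand is analytic and integrable in a strip, so the error is uniformly negligible. At each node $t$ write
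\[
e^{-|\ell-\ell'|^2/4t}=(\pi t)^{-d/2}\int_{\R^d}e^{-|\ell-z|^2/2t}e^{-|\ell'-z|^2/2t}\,dz .
\]
Discretize this integral on a grid of spacing $\sqrt t/\log N$, and set each Gaussian to zero beyond distance $\sqrt t\log N$. The error is negligible by Poisson summation. Finally, keep only the nodes $t$ in a wide enough range $[N^{-O(1)},N^{O(1)}]$.

This gives $C=BB^\top+E$. The columns of $B$ are indexed by pairs $(t,z)$, each row has $\Ot(1)$ nonzero entries, and $E$ is negligible. We first choose a negligible $\lambda>0$, and then make $\|E\|$ and the sum of the operator norms of all the errors above at most $\lambda/2$. Replacing $C$ by $BB^\top+\lambda I$ changes the log density of \eqref{e:normal} negligibly, up to a constant, on its bounded support. Step 1 of Algorithm 1 now costs $\Ot(n)$.

The lifted regression coefficients have dimension $\Ot(1)$. We minimize over them by the ellipsoid method, so it suffices to solve the penalized program with them fixed. Grouping the other variables by location, this program reads
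\[
\min_u\ \tfrac12(u-\eta)^\top\bC^{-1}(u-\eta)+\sum_ip_i(u_i),\qquad \bC=\bB\bB^\top+\mathbf D .
\]
Each $p_i$ is convex and Lipschitz on a polynomial cube of dimension $\Ot(1)$, and infinite outside it. The matrix $\bB$ is a direct sum of rescaled copies of the matrices $B$, one for each process and Fourier mode. The matrix $\mathbf D$ is diagonal and at least inverse polynomial. It contains the terms $\lambda I$ and the variances of the epigraph variables.

By Fenchel duality, the solution is $u=\eta-\bC y$, where $y$ minimizes $\frac12y^\top\bC y+\sum_i\psi_i(y_i)$ with $\psi_i(y_i)=p_i^*(y_i)-\eta_i\cdot y_i$. The two optimal values are opposite. Each $\psi_i$ is convex with polynomial Lipschitz constant, and the ellipsoid method evaluates it in time $\Ot(1)$.

Let $\bC_r$ be obtained from $\bC$ by keeping only the columns of $\bB$ with $t\le r^2$, and put $\|y\|_r^2=y^\top\bC_ry$. A \emph{problem at scale $r$} is to minimize
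\begin{equation}\label{e:scale}
F(y)=\tfrac12\|y\|_r^2+\sum_{i\in I}\psi_i(y_i)
\end{equation}
over $y$ supported on a set $I$ of locations in a cube of side $2r$, for any functions $\psi_i$ with the properties just listed. Our problem is at a polynomial scale. At a small enough inverse polynomial scale we have $|I|\le1$, and the ellipsoid method applies.

\subsection{From one scale to the next}

Let $r'=r/R$ with $R\ge2$. Take a smooth nonnegative partition of unity $\chi_c(\ell)=\chi(\ell/r'-c)$, $c\in\Z^d$, subordinate to the open cubes of side $2r'$ centered at $r'c$. Let $I_c$ be the part of $I$ in cube $c$. Each location lies in at most $2^d$ of these sets, and we discard the empty ones.

\begin{lemma}\label{l:loc}
There is a constant $A\ge2^d$, depending only on $d$ and $\nu_1,\dots,\nu_q$, such that for all $y$, and all $y_c$ supported on $I_c$,
\[
\Big\|\sum_cy_c\Big\|_{r'}^2\le A\sum_c\|y_c\|_{r'}^2,\qquad\sum_c\|\chi_cy\|_{r'}^2\le A\|y\|_{r'}^2 .
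\]
\end{lemma}

\begin{proof}
Both inequalities are clear for diagonal forms, and they can be checked separately for each process and mode. The discretization errors are at most half of the diagonal term. So we may use the kernel given by the trapezoidal sum over all nodes $t\le r'^2$, with exact Gaussians.

Let $s=\nu+d/2$. The spectral density of this kernel is proportional to $\sum_{t\le r'^2}t^se^{-t(\kappa^2+|\xi|^2)}$. Up to a scalar and factors depending only on $s$, this equals $(m^2+|\xi|^2)^{-s}$, where $m^2=\kappa^2+r'^{-2}$. Rescale space so that $m=1$. The form becomes the squared $H^{-s}(\R^d)$ norm of $\sum_iy_i\delta_{\ell_i}$, and the cubes have side at least two.

Consider any family of cutoffs with bounded overlap and uniformly bounded derivatives. By the Leibniz rule, the maps $g\mapsto(\chi_cg)_c$ and $(g_c)_c\mapsto\sum_c\chi_cg_c$ are bounded between $H^l$ and $\ell^2(H^l)$ for integers $l\ge0$. Interpolation gives the same for $l=s$. The two maps are adjoint, so they are also bounded for $l=-s$. The first map gives the second inequality. The second map, with wider cutoffs equal to one on the cubes, gives the first.
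\end{proof}

We now use an overlapping Schwarz step, splitting the error with a partition of unity as in Tai (2003), but keeping the long-range interaction exact. Write $\bC_r=\bC_{r'}+\bB_+\bB_+^\top$, where $\bB_+$ holds the columns with $r'^2<t\le r^2$. Let $\theta=A^{-2}$. Given the current point $y$, and corrections $h_c$ supported on $I_c$, define
\begin{align*}
S_c(h_c)&=(\bC_ry)\cdot h_c+\frac{\theta A}2\|h_c\|_{r'}^2+\sum_{i\in I_c}\big\{\psi_i(y_i+h_{c,i})-\psi_i(y_i)\big\},\\
S(h)&=\sum_cS_c(h_c)+\frac\theta2\Big|\bB_+^\top\sum_ch_c\Big|^2 .
\end{align*}

\begin{lemma}\label{l:contract}
If $h$ minimizes $S$, then $F(y+\theta\sum_ch_c)-\min F\le(1-\theta)(F(y)-\min F)$.
\end{lemma}

\begin{proof}
Since $2^d\theta\le1$, the point $y_i+\theta\sum_ch_{c,i}$ is a convex combination of $y_i$ and the points $y_i+h_{c,i}$. Together with the first inequality of Lemma~\ref{l:loc}, this gives
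\[
F\Big(y+\theta\sum_ch_c\Big)\le F(y)+\theta S(h)\quad\text{for every }h.
\]
Let $y+e$ minimize $F$, and try $h_c=\chi_ce$. By convexity and $\sum_c\chi_c=1$, the increments of $\psi_i$ sum to at most $\psi_i(y_i+e_i)-\psi_i(y_i)$. By the second inequality of Lemma~\ref{l:loc}, the quadratic terms sum to at most $\frac12\|e\|_r^2$. Hence $\min S\le F(y+e)-F(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:matern}]
By Lemma~\ref{l:contract} and its proof, problem \eqref{e:scale} is solved from $y=0$ by $O(\log N)$ minimizations of $S$, each to negligible error. Computing $\bC_ry$ on $I$ costs $\Ot(|I|)$.

Write $\frac\theta2|v|^2=\max_\zeta\{\zeta\cdot v-|\zeta|^2/2\theta\}$ and exchange the minimum and the maximum. Minimizing $S$ is then dual to minimizing
\begin{equation}\label{e:coarse}
\frac{|\zeta|^2}{2\theta}+\sum_cF_c(\zeta),\qquad F_c(\zeta)=-\min_{h_c}\big\{S_c(h_c)+\zeta\cdot\bB_+^\top h_c\big\}.
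\end{equation}
The optimal $h_c$ are the inner minimizers at the optimal $\zeta$. All these problems are strongly convex with inverse polynomial modulus. Hence their solutions are polynomial, $F_c$ has a polynomial Lipschitz constant on polynomial cubes, and negligible errors in the objectives cause negligible errors in $h$.

The function $F_c$ is convex and depends only on the coordinates of $\zeta$ whose columns meet $I_c$. There are $\Ot(1)$ of these, because there are $\Ot(1)$ nodes $t$ and each relevant grid has spacing at least $r'/\log N$. After division by $\theta A$, evaluating $F_c$ is a problem at scale $r'$ on $I_c$.

Apply Proposition~\ref{p:ipm} to \eqref{e:coarse}. Give weight $|I_c|$ to $F_c$, and weight one to the quadratic term of each coordinate that occurs in some $F_c$. Then $W=\Ot(|I|)$, and the linear systems have order $\Ot(R^d)$. By (i) and (iii), a problem at scale $r$ is solved with $\Ot(R^{3d}|I|)$ operations, plus calls at scale $r/R$ whose sizes sum to $\Ot(|I|)$.

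Take $R=N^{\delta/4d}$. The recursion has constant depth, so all magnitudes and inverse accuracies remain polynomial, and the calls at each level have total size $\Ot(n)$. The cost is $\Ot(nR^{3d})=O(nN^\delta)$. Proposition~\ref{p:lift} completes the proof.
\end{proof}

\section{Discussion}

For log-concave spatial models, the cost of a posterior draw can be bounded in terms of the graph or the covariance kernel alone, as in the Gaussian case. The strength of spatial correlation, the type of the outcomes and the presence of constraints affect only subpolynomial factors. Repeated runs give independent draws.

The results have three limitations. First, loadings, ranges and dispersion parameters are fixed. Our algorithms can supply the joint update of the latent field and regression coefficients within a Gibbs sampler, but we do not bound the mixing time of the outer chain. Second, log-concavity excludes Student-t processes and mixture likelihoods, and (F2) excludes convex factors given only as black boxes. Third, the bounds are asymptotic. The logarithmic powers are large, Theorem~\ref{t:mesh} uses fast matrix multiplication, and we do not claim that the algorithms are competitive as written. Whether a small number of Fourier modes already gives useful accuracy is a natural question for numerical work.

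\appendix
\bigskip
\begin{center}{\Large\textsc{Supplementary Material}}\end{center}

\section{Dimensional reduction}\label{a:lift}

We prove Proposition~\ref{p:lift}. After the change of variables $x\mapsto C^{-1/2}(x-\mu)$, we may assume that $\mu=0$ and $C=I$, and that $K\subset\R^n$ contains a ball of inverse polynomial radius about a point $x_0$.

Let $A=(1-\Delta)^k$ and $\Gamma=4\pi k(1-\Delta)^{k-1}$ act on $\R^n$-valued functions on $\T$ or $\R^2$, and put $\|w\|_k^2=\langle w,Aw\rangle$. Up to an absolute constant, this norm dominates the suprema of $|w|$ and $|\nabla w|$. Let $\Pi$ be the projection onto frequencies $|p|\le1$ on $\T$, and let $\xi=\sum_j\sqrt{\gamma_j}\zeta_je_j$. This is a stationary Gaussian field with covariance $\Gamma\Pi$. Program \eqref{e:lift} minimizes
\[
J(\phi)=\tfrac12\|\phi\|_k^2-\langle\xi,\phi\rangle+\int_\T c\cdot\phi
\]
over $K$-valued functions in the range of $\Pi$. Call its solution $\phi^*$. Given $\Lambda\ge1$, we write $\epsilon$ for any quantity of size $O(\Lambda^3e^{-c_0k})$, with absolute constants and $c_0>0$.

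\subsection{Green's functions}

\begin{lemma}\label{l:green}
Let $H,H'$ be continuous symmetric matrix fields on $\T$, with values between $0$ and $\Lambda I$. Let $G,G'$ be the kernels of $(A+H)^{-1}$ and $(A+H')^{-1}$, and let $b,b'$ be unit vectors.
\begin{itemize}
\item[(a)] If $y$ is at distance at least $L/4$ from $0$, then $\|G(0,y)\|\le\epsilon$ and $|\langle G(\cdot,0)b,\Gamma\Pi G'(\cdot,y)b'\rangle|\le\epsilon$.
\item[(b)] If $|y|\le L/4$ and $i\in\{1,2\}$, then $\langle G(\cdot,0)b,\Gamma\partial_i\Pi G(\cdot,y)b'\rangle=2\pi y_i\,b^\top G(0,y)b'+\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
We first remove $\Pi$. If $w=G(\cdot,y)b$, then $\|w\|_k=O(1)$ and $Aw=\delta_yb-Hw$. So its Fourier coefficients are $O(\Lambda)(1+|p|^2)^{-k}$. Frequencies $|p|>1$ therefore contribute $O(\Lambda^2kL^22^{-k})$ to either pairing.

Extend $H$ periodically, and let $\tilde G$ be the Green's function on $\R^2$. We use the Combes--Thomas argument. For $\vartheta\in\mathbb C^2$ with $|\vartheta|\le1/(4k)$, the operator $A_\vartheta=e^{\vartheta\cdot z}Ae^{-\vartheta\cdot z}$ has symbol $(1+|p|^2)^k(1+s)^k$, where $|s|\le|\vartheta|+|\vartheta|^2$. Since $|(1+s)^k-1|\le1/2$ and $H\succeq0$,
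\[
\operatorname{Re}\langle w,(A_\vartheta+H)w\rangle\ge\tfrac12\|w\|_k^2 .
\]
For $w=\tilde G(\cdot,y)b$, the identity $e^{\vartheta\cdot(z-y)}w=(A_\vartheta+H)^{-1}\delta_yb$ holds for imaginary $\vartheta$, and hence for all these $\vartheta$ by analyticity. Thus $\|e^{\vartheta\cdot(z-y)}w\|_k=O(1)$, and in particular $\|\tilde G(z,y)\|=O(e^{-|z-y|/4k})$.

Let $P$ be $\Gamma$ or $\Gamma\partial_i$. Its conjugated symbol is $O(k)(1+|p|^2)^k$. Placing opposite exponential weights on the two arguments gives
\begin{equation}\label{e:decay}
|\langle\tilde G(\cdot,0)b,P\tilde G'(\cdot,y)b'\rangle|=O(ke^{-|y|/4k}).
\end{equation}

Multiplication by $z_i$ commutes with $H$, so $[A+H,z_i]=-2k(1-\Delta)^{k-1}\partial_i=-\Gamma\partial_i/2\pi$. For $w=\tilde G(\cdot,0)b$ and $w'=\tilde G(\cdot,y)b'$, it follows that
\begin{equation}\label{e:comm}
\langle w,\Gamma\partial_iw'\rangle=2\pi\big(\langle z_iw,\delta_yb'\rangle-\langle\delta_0b,z_iw'\rangle\big)=2\pi y_i\,b^\top\tilde G(0,y)b'.
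\end{equation}

Finally, $G(\cdot,y)=\sum_{m\in\Z^2}\tilde G(\cdot,y+Lm)$, and each pairing on $\T$ unfolds into the sum over $m$ of the planar pairings with poles $0$ and $y+Lm$. Since $L=k^2$, the decay bounds show that all poles at distance at least $L/4$ from $0$ together contribute $\epsilon$. This proves (a). Applying \eqref{e:comm} to the term $m=0$ proves (b).
\end{proof}

\subsection{Smooth potentials}

Let $V$ be convex with $\Lambda$-Lipschitz gradient. Put $\pi_V\propto e^{-|x|^2/2-V}$ and $U(x)=x+\nabla V(x)$. Let $\phi$ minimize $\frac12\|\phi\|_k^2-\langle\xi,\phi\rangle+\int_\T V(\phi)$ over all of $H^k(\T)$, so that $A\phi+\nabla V(\phi)=\xi$.

\begin{lemma}\label{l:smooth}
If $Z$ is an independent standard normal vector and $\sigma_0>0$, then
\[
\TV\big(\phi(0)+\sigma_0Z,\ \pi_V\big)\le n\epsilon/\sigma_0+4\Lambda\sigma_0\sqrt n .
\]
\end{lemma}

\begin{proof}
By mollification we may assume that $V$ is smooth. By the implicit function theorem, $\xi\mapsto\phi$ is smooth with derivative $(A+H)^{-1}$, where $H=\nabla^2V(\phi)$. Fix a coordinate $j$ and a smooth, bounded, $1$-Lipschitz function $g$. Set
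\[
X=g(\phi(0)),\qquad Y_y=U_j(\phi(y)),\qquad F(y)=\E[XY_y].
\]
The variables $X$ and $Y_y$ are Lipschitz functions of the finite-dimensional Gaussian $\xi$. Their gradients are $\mathcal DX=\Pi G(\cdot,0)\nabla g$ and $\mathcal DY_y=\Pi G(\cdot,y)\nabla U_j$, and $|\nabla U_j|\le2\Lambda$. The proof of Lemma~\ref{l:green} lost only a factor $\Lambda^2$, so this extra factor is absorbed in $\epsilon$.

Translating $\xi$ translates $\phi$, so $\partial_{y_i}Y_y=\langle\mathcal DY_y,\partial_i\xi\rangle$. Integrate by parts in $\xi$. The term containing the second derivative of $Y_y$ vanishes, because $\Gamma\partial_i$ is antisymmetric. By Lemma~\ref{l:green}(b), for $|y|\le L/4$,
\[
\partial_iF(y)=-\E\langle\mathcal DX,\Gamma\partial_i\mathcal DY_y\rangle=-2\pi y_i\,r(y)+\epsilon,
\]
where $r(y)=\E[\nabla g(\phi(0))^\top G(0,y)\nabla U_j(\phi(y))]$. Integrate along rays and average over their direction. If $\bar F$ is the mean of $F$ on the circle $|y|=L/4$, we obtain
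\begin{equation}\label{e:ward}
F(0)-\bar F=\int_{|y|\le L/4}r+\epsilon=\int_\T r+\epsilon,
\end{equation}
using Lemma~\ref{l:green}(a) in the last step.

The function $y\mapsto\nabla U_j(\phi(y))$ is the image under $A+H$ of the constant function equal to the $j$th basis vector. Therefore $\int_\T r=\E\,\partial_jg(\phi(0))$.

Integrating the equation for $\phi$ over $\T$ and using stationarity gives $\E Y_y=0$. So $F(y)$ is a covariance, and the Gaussian covariance identity gives
\[
F(y)=\int_0^1\E\langle\mathcal DX(\xi),\Gamma\,\mathcal DY_y(\xi_t)\rangle\,dt,
\]
where $\xi_t$ is a copy of $\xi$ with correlation $t$. By Lemma~\ref{l:green}(a), $|\bar F|\le\epsilon$. Thus \eqref{e:ward} becomes an approximate Stein identity:
\begin{equation}\label{e:stein}
\big|\E[(\partial_jg-U_jg)(\phi(0))]\big|\le\epsilon\,\|\nabla g\|_\infty .
\end{equation}

Let $P_t$ be the Langevin semigroup of $\pi_V$, with generator $\Delta-U\cdot\nabla$. For smooth $h$ with values in $[0,1]$, the reverse Poincar\'e inequality gives $|\nabla P_th|\le(e^{2t}-1)^{-1/2}$ (Bakry et al., 2014, Section 4.7). So the vector field $v=-\int_0^\infty\nabla P_th\,dt$ satisfies $|v|\le2$ and $\operatorname{div}v-U\cdot v=h-\pi_V(h)$.

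Evaluate this equation at $\phi(0)+\sigma_0Z$ and take expectations. Replacing the argument of $U$ by $\phi(0)$ costs at most $4\Lambda\sigma_0\sqrt n$. What remains is bounded by \eqref{e:stein}, applied to the coordinates of $v*\cN(0,\sigma_0^2I)$, which are $(2/\sigma_0)$-Lipschitz.
\end{proof}

\subsection{Hard constraints}

\begin{proof}[Proof of Proposition~\ref{p:lift}]
Take $V(x)=c\cdot x+\frac\Lambda2\dist(x,K)^2$. Below, $M$ denotes a power of $N$ that may change from line to line, but does not depend on $\Lambda$ or on $k\le N$.

Points within distance $s$ of $K$ lie in the dilate of $K$ about $x_0$ by the factor $1+Ms$. Such a dilation multiplies the integral of $e^{-|x|^2/2-c\cdot x}$ over $K$ by at most $e^{Ms}$. Hence $\TV(\pi_V,\pi)\le M\Lambda^{-1/2}$. Contracting $K$ instead shows that translating $\pi$ by a vector $v$ changes it by at most $M|v|$ in total variation.

Next we compare $\phi$ with $\phi^*$. Since $\E\langle\xi,A^{-1}\xi\rangle\le4\pi knD$, we have $\langle\xi,A^{-1}\xi\rangle\le M$ except with negligible probability. On this event, comparison with the constant function $x_0$ gives
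\[
\|\phi\|_k\le M,\qquad\Lambda\int_\T\dist(\phi,K)^2\le M .
\]
So $\phi$ is $M$-Lipschitz, and since $\T$ is two-dimensional, $\sup\dist(\phi,K)\le M\Lambda^{-1/4}$.

On frequencies $|p|>1$, the equation for $\phi$ reads $A\phi=-\nabla V(\phi)$. Hence $\|\phi-\Pi\phi\|_k\le M\Lambda2^{-k/2}$. Suppose $2^k\ge\Lambda^3$, and contract $\Pi\phi$ toward $x_0$ by the factor $1-M\Lambda^{-1/4}$. This gives a feasible $\psi$ with $\|\psi-\phi\|_k\le M\Lambda^{-1/4}$.

The penalty is nonnegative and vanishes at $\phi^*$, so $J(\phi)\le J(\phi^*)$. By strong convexity,
\[
\tfrac12\|\psi-\phi^*\|_k^2\le J(\psi)-J(\phi^*)\le J(\psi)-J(\phi)\le M\Lambda^{-1/4}.
\]
Therefore $|\phi(0)-\phi^*(0)|\le M\Lambda^{-1/8}$.

We now choose the parameters in order. Take $\sigma$ so small that adding Gaussian noise of scale at most $\sigma$ changes $\pi$ negligibly. Take a polynomial $\Lambda$ for which $M\Lambda^{-1/8}/\sigma$ is negligible. Take $\sigma_0<\sigma$, and then $k=O(\log N)$, so that the bound in Lemma~\ref{l:smooth} is negligible and $2^k\ge\Lambda^3$.

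Then $\phi(0)+\sigma_0Z$ is negligibly far from $\pi$, and after adding further noise so is $\phi(0)+\sigma Z$. Moving the center by a distance $s$ costs at most $s/\sigma$ in total variation. So $\phi(0)$ may be replaced by $\phi^*(0)$, or by any approximation of it with negligible error.
\end{proof}

\section{The interior point method}\label{a:ipm}

We prove Proposition~\ref{p:ipm}. The exponential potential and the dyadic refresh schedule follow Cohen et al.\ (2021), Lee et al.\ (2019) and Dong et al.\ (2021). We use the entropic barrier in its dual form, so that only rough Monte Carlo estimates of moments are needed.

\subsection{Barrier and starting point}

For a large polynomial $M$, let
\[
\mathcal K_\alpha=\{(x_\alpha,t_\alpha):\|x_\alpha\|_\infty\le N,\ F_\alpha(x_\alpha)\le t_\alpha\le M\}.
\]
Write $y=(x,t)$, $y_\alpha=P_\alpha y=(x_\alpha,t_\alpha)$ and $c\cdot y=\sum_\alpha t_\alpha$. We minimize $c\cdot y$ subject to $y_\alpha\in\mathcal K_\alpha$, discarding coordinates that lie in no scope.

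Let $m_\alpha(\theta)$ and $\Sigma_\alpha(\theta)=\nabla m_\alpha(\theta)$ be the mean and covariance of the density proportional to $e^{\theta\cdot y}$ on $\mathcal K_\alpha$. Write $|h|_\Sigma^2=h^\top\Sigma h$. We use the following standard properties of the entropic barrier (Bubeck and Eldan, 2019; Chewi, 2023).
\begin{itemize}
\item[(E1)] If $|h|_{\Sigma(\theta)}\le1/4$, then $\Sigma(\theta+h)$ lies between $(1\pm O(|h|_{\Sigma(\theta)}))\Sigma(\theta)$.
\item[(E2)] $|\theta|_{\Sigma(\theta)}^2\le d_0$, and $\max_{y\in\mathcal K}\theta\cdot(y-m(\theta))\le d_0$.
\item[(E3)] If $|y-m(\theta)|_{\Sigma(\theta)^{-1}}<1$, then $y\in\mathcal K$.
\end{itemize}

The state is $(y,\theta,s)$, with $s>0$ and $\sum_\alpha w_\alpha P_\alpha^\top\theta_\alpha=-sc$. For a small absolute constant $b$, put
\[
r_\alpha=y_\alpha-m_\alpha(\theta_\alpha),\qquad\gamma_\alpha=|r_\alpha|_{\Sigma_\alpha^{-1}},\qquad\rho_\alpha=(b^2+\gamma_\alpha^2)^{1/2}.
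\]
We will maintain $\rho_\alpha\le4b$. Then $y$ is feasible by (E3), and (E2) gives
\begin{equation}\label{e:gap}
\sum_\alpha w_\alpha\theta_\alpha\cdot(z_\alpha-y_\alpha)\le2d_0W\quad\text{for all }z_\alpha\in\mathcal K_\alpha .
\end{equation}
Taking the $z_\alpha$ from an optimal point shows that $c\cdot y$ is within $2d_0W/s$ of the minimum. We stop when $s\ge2d_0WN$.

Start from $x=0$ and $t_\alpha=M/2$, with $\theta_\alpha=(0,-s/w_\alpha)$ and $sM$ negligible. After rescaling its coordinates, each tilted law is negligibly far from the uniform law on a box centered at $y_\alpha$. So initially $\rho_\alpha\le2b$. Moreover, taking $z_\alpha$ in \eqref{e:gap} to be the initial point plus $\theta_\alpha/|\theta_\alpha|$ shows that $\theta$ stays polynomial.

\subsection{One iteration}

Set
\[
\lambda=b^{-1}\log(2W),\qquad\eta=b^2/\lambda,\qquad h=\eta/(2\sqrt{d_0W}).
\]
Suppose we hold estimates $\bar\Sigma_\alpha$ between $(1\pm\eta)\Sigma_\alpha$, and $\bar m_\alpha$ with $|\bar m_\alpha-m_\alpha|_{\Sigma_\alpha^{-1}}\le\eta$. Let $Q^2=\sum_\alpha w_\alpha e^{2\lambda\rho_\alpha}$, and define $\bar r_\alpha,\bar\rho_\alpha,\bar Q$ from the estimates in the same way. Put
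\[
v_\alpha=-\eta\,\frac{e^{\lambda\bar\rho_\alpha}}{\bar Q}\,\frac{\bar r_\alpha}{\bar\rho_\alpha}.
\]
Multiply $s$ by $1+h$, and add to $(y,\theta)$ the solution of
\[
P_\alpha\Delta y-\bar\Sigma_\alpha\Delta\theta_\alpha=v_\alpha,\qquad\sum_\alpha w_\alpha P_\alpha^\top(\Delta\theta_\alpha-h\theta_\alpha)=0 .
\]
This preserves the linear constraint on $\theta$. It requires one solve with $\sum_\alpha w_\alpha P_\alpha^\top\bar\Sigma_\alpha^{-1}P_\alpha$, and eliminating each $t_\alpha$ gives the form in (i). The number of iterations is $T=O(h^{-1}\log N)=\Ot(\sqrt W)$.

In the norm $(\sum_\alpha w_\alpha|\cdot|^2_{\bar\Sigma_\alpha^{-1}})^{1/2}$, the vector $(P_\alpha\Delta y)_\alpha$ is an orthogonal projection of $(v_\alpha+h\bar\Sigma_\alpha\theta_\alpha)_\alpha$. Both summands have norm at most $\eta$, the second by (E2). Hence $\beta_\alpha=|\Delta\theta_\alpha|_{\bar\Sigma_\alpha}+|v_\alpha|_{\bar\Sigma_\alpha^{-1}}$ satisfies
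\begin{equation}\label{e:step}
\sum_\alpha w_\alpha\beta_\alpha^2\le16\eta^2,\qquad\text{and so}\quad\beta_\alpha\le4\eta .
\end{equation}

By (E1), the new residual is $r_\alpha+v_\alpha$ plus an error of norm $O(\eta\beta_\alpha)$, and the norm itself changes by a factor $1+O(\beta_\alpha)$. Use $\Delta\rho\le\Delta(\rho^2)/2\rho$, together with $b\le\rho_\alpha\le4b$ and $\eta\le b^2$. This gives
\[
\Delta\rho_\alpha\le\frac{r_\alpha^\top\Sigma_\alpha^{-1}v_\alpha}{\rho_\alpha}+O(b\beta_\alpha)
=-\frac{\eta e^{\lambda\rho_\alpha}}Q\Big(\frac{\gamma_\alpha^2}{\rho_\alpha^2}+O(b)\Big)+O(b\beta_\alpha).
\]
The equality uses $|\bar\rho_\alpha-\rho_\alpha|=O(\eta)$ and $\lambda\eta=b^2$. All implied constants are independent of $b$.

The middle expression is $O(\beta_\alpha)$ in absolute value, and $\lambda\beta_\alpha\le4b^2$. Expanding the exponential, and applying Cauchy--Schwarz with \eqref{e:step}, the potential $\Phi=\sum_\alpha w_\alpha e^{\lambda\rho_\alpha}$ satisfies
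\[
\Delta\Phi\le-\frac{\lambda\eta}Q\sum_\alpha w_\alpha e^{2\lambda\rho_\alpha}\frac{\gamma_\alpha^2}{\rho_\alpha^2}+O(b)\lambda\eta Q .
\]

Suppose some $\rho_\alpha\ge3b$. The terms with $\rho_\alpha\le2b$ then contribute at most $We^{4\lambda b}\le Q^2/2$ to $Q^2$. All other terms have $\gamma_\alpha^2/\rho_\alpha^2\ge3/4$. So $\Delta\Phi\le\lambda\eta Q(-3/8+O(b))<0$. If instead all $\rho_\alpha<3b$, then $\Phi\le2We^{3\lambda b}=e^{4\lambda b}$ after the step. By induction $\Phi\le e^{4\lambda b}$ at all times, which gives $\rho_\alpha\le4b$.

\subsection{Refreshing the estimates}

A refresh estimates $m_\alpha$ and $\Sigma_\alpha$ at the current $\theta_\alpha$ to accuracy $\eta/4$. The marginal density of $x_\alpha$ is log-concave on a cube. Since $\theta_\alpha$ is polynomial, one evaluation of $F_\alpha$ gives this density, up to normalization, with negligible relative error. Annealing from the uniform law, with rounding and a Metropolis ball walk at each temperature, samples it with $\Ot(1)$ evaluations and operations (Lov\'asz and Vempala, 2006, 2007). The density enters only through acceptance probabilities, so the evaluation errors alter the run with negligible probability. Given $x_\alpha$, the variable $t_\alpha$ is a truncated exponential. The empirical moments of $\Ot(\eta^{-2})=\Ot(1)$ draws have the required accuracy, except with negligible probability.

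Let $\eta'=c_1\eta/\log(2T)$, for a small constant $c_1$. After iteration $i$, we refresh term $\alpha$ if, for some $l$ with $2^l\mid i$, the sum of $\beta_\alpha$ over the last $2^l$ iterations exceeds $\eta'$.

The time since the last refresh of $\alpha$ is a union of $O(\log(2T))$ dyadic intervals, none of which triggered a refresh. So $\theta_\alpha$ has moved by $O(c_1\eta)$ in the norm $|\cdot|_{\bar\Sigma_\alpha}$. By (E1), the estimates remain accurate to $\eta$, as assumed above.

By \eqref{e:step} and the triangle inequality, over any $2^l$ iterations
\[
\sum_\alpha w_\alpha\Big(\sum\beta_\alpha\Big)^2\le16\cdot4^l\eta^2 .
\]
The terms triggered at level $l$ therefore have total weight at most $16\cdot4^l(\eta/\eta')^2=\Ot(4^l)$. The weights of all refreshes sum to at most
\[
W+\sum_{2^l\le T}2^{-l}T\cdot\Ot(4^l)=W+\Ot(T^2)=\Ot(W).
\]
This proves (ii) and (iii).\qed

\section*{References}
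\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

S. Albeverio, F. C. De Vecchi, and M. Gubinelli. Elliptic stochastic quantization. \emph{Annals of Probability}, 48, 2020. arXiv:1812.04422.

R. Altmeyer. Polynomial time guarantees for sampling based posterior inference in high-dimensional generalised linear models. Preprint, 2022.

F. Ascolani, H. Lavenant, and G. Zanella. Entropy contraction of the Gibbs sampler under log-concavity. Preprint, 2024.

D. Bakry, I. Gentil, and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

J. M. Bardsley, A. Solonen, H. Haario, and M. Laine. Randomize-then-optimize: a method for sampling from posterior distributions in nonlinear inverse problems. \emph{SIAM Journal on Scientific Computing}, 36, 2014.

G. Beylkin and L. Monz\'on. Approximation by exponential sums revisited. \emph{Applied and Computational Harmonic Analysis}, 28, 2010.

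S. Bubeck and R. Eldan. The entropic barrier: exponential families, log-concave geometry, and self-concordance. \emph{Mathematics of Operations Research}, 44, 2019.

S. Chewi. The entropic barrier is $n$-self-concordant. In \emph{Geometric Aspects of Functional Analysis}. Springer, 2023.

M. B. Cohen, Y. T. Lee, and Z. Song. Solving linear programs in the current matrix multiplication time. \emph{Journal of the ACM}, 68, 2021.

D. Coppersmith and S. Winograd. Matrix multiplication via arithmetic progressions. \emph{Journal of Symbolic Computation}, 9, 1990.

A. Datta, S. Banerjee, A. O. Finley, and A. E. Gelfand. Hierarchical nearest-neighbor Gaussian process models for large geostatistical datasets. \emph{Journal of the American Statistical Association}, 111, 2016.

S. Dong, Y. T. Lee, and G. Ye. A nearly-linear time algorithm for linear programs with small treewidth. In \emph{STOC}, 2021. arXiv:2011.05365.

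S. Dong, H. Jiang, Y. T. Lee, S. Padmanabhan, and G. Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. In \emph{NeurIPS}, 2022. arXiv:2208.03811.

S. Dong, G. Goranci, L. Li, S. Sachdeva, and G. Ye. Fast algorithms for separable linear programs. In \emph{SODA}, 2024.

G. N. Frederickson. Ambivalent data structures for dynamic 2-edge-connectivity and $k$ smallest spanning trees. \emph{SIAM Journal on Computing}, 26, 1997.

A. George. Nested dissection of a regular finite element mesh. \emph{SIAM Journal on Numerical Analysis}, 10, 1973.

M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

A. Gu, B. Shi, K. Tian, and H. Yang. Polytope sampling at the speed of isoperimetry, 2026. arXiv:2610.23775.

A. Klein, L. J. Landau, and J. F. Perez. Supersymmetry and the Parisi--Sourlas dimensional reduction: a rigorous proof. \emph{Communications in Mathematical Physics}, 94, 1984.

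Y. T. Lee, Z. Song, and Q. Zhang. Solving empirical risk minimization in the current matrix multiplication time. In \emph{COLT}, 2019. arXiv:1905.04447.

R. J. Lipton, D. J. Rose, and R. E. Tarjan. Generalized nested dissection. \emph{SIAM Journal on Numerical Analysis}, 16, 1979.

Y. P. Liu, R. Peng, A. Stepin, and C. Tang. Near-optimal oracle bounds for isotropic rounding, 2026. arXiv:2610.06706.

L. Lov\'asz and S. Vempala. Fast algorithms for logconcave functions: sampling, rounding, integration and optimization. In \emph{FOCS}, 2006.

L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures \& Algorithms}, 30, 2007.

R. Nickl and S. Wang. On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. \emph{Journal of the European Mathematical Society}, 26, 2024.

OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math, 2026.

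G. Papandreou and A. L. Yuille. Perturb-and-MAP random fields. In \emph{ICCV}, 2011.

G. Parisi and N. Sourlas. Random magnetic fields, supersymmetry, and negative dimensions. \emph{Physical Review Letters}, 43, 1979.

M. Peruzzi and D. B. Dunson. Spatial meshing for general Bayesian multivariate models. \emph{Journal of Machine Learning Research}, 25, 2024. arXiv:2201.10080.

J. Renegar. On the computational complexity and geometry of the first-order theory of the reals, Part I. \emph{Journal of Symbolic Computation}, 13, 1992.

H. Rue. Fast sampling of Gaussian Markov random fields. \emph{Journal of the Royal Statistical Society B}, 63, 2001.

H. Rue, S. Martino, and N. Chopin. Approximate Bayesian inference for latent Gaussian models by using integrated nested Laplace approximations. \emph{Journal of the Royal Statistical Society B}, 71, 2009.

F. Sch\"afer, M. Katzfuss, and H. Owhadi. Sparse Cholesky factorization by Kullback--Leibler minimization. \emph{SIAM Journal on Scientific Computing}, 43, 2021.

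X.-C. Tai. Rate of convergence for some constraint decomposition methods for nonlinear variational inequalities. \emph{Numerische Mathematik}, 93, 2003.

A. V. Vecchia. Estimation and model identification for continuous spatial processes. \emph{Journal of the Royal Statistical Society B}, 50, 1988.

D. Zilber and M. Katzfuss. Vecchia--Laplace approximations of generalized Gaussian processes for big non-Gaussian spatial data. \emph{Computational Statistics \& Data Analysis}, 153, 2021.

\endgroup
\end{document}
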